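\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mf}{\mathfrak}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Speh representations for symmetric spaces]{Speh representations and the non-tempered spectrum of $p$-adic symmetric spaces}
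\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50; Secondary 22E35, 43A85}
\keywords{Relative discrete series, Plancherel formula, symmetric space, Speh representation, Langlands quotient}

\begin{abstract}
Let $H\subset G$ be reductive groups over a $p$-adic field. We attach to $X=H\bs G$ a Levi subgroup $M$ and an exponent $\nu$, and we prove that $\nu$ is the largest Langlands exponent in $L^2(X)$. If a certain modular character is trivial, then the part of $L^2(X)$ with exponent $\nu$ is obtained from the tempered representation $L^2(H\cap M\bs M)$ by taking Langlands quotients, with the same Plancherel measure and the same multiplicities. This applies to every symmetric space with $H$ quasi-split, and $\nu$ is then given by the Arthur $\SL(2)$ of Sakellaridis and Venkatesh. In particular, the Speh representations of all these spaces are unitary and relatively discrete.
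\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $F$ be a nonarchimedean local field of characteristic zero and of any residual characteristic. Let $G$ be a connected reductive group over $F$ and let $H$ be a reductive subgroup. We study the space $L^2(X)$, where $X=H\bs G$, when it is not tempered. Our main result, Theorem~\ref{thm-main}, is a Plancherel formula for its most non-tempered part.

The model is the case $G=\GL_{2n}(F)$, $H=\Sp_{2n}(F)$. For a discrete series representation $\delta$ of $\GL_n(F)$, the Speh representation is the Langlands quotient of $|\det|^{1/2}\delta\times|\det|^{-1/2}\delta$. Smith \cite{Smith} showed that it is relatively discrete, a result that he attributes to Jacquet. He induces from a $\theta$-stable parabolic subgroup, where $\theta$ is the involution defining $H$. He expects such constructions to generalize, and he points out a difficulty: the induced representation is reducible, and the invariant linear form has to pass to its quotient. For the symplectic group this comes from the disjointness of Whittaker and symplectic models.

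We carry out the construction for a general pair $(G,H)$. An elementary maximization problem determines a vector $\nu$, a parabolic subgroup $P=MN$ and an $M$-space $Y=(H\cap M)\bs M$. For a tempered representation $\tau$ of $M$, we call the Langlands quotient $\U(\tau)$ with data $(P,\tau,\nu)$ a Speh representation of $X$. We prove that all Langlands exponents in $L^2(X)$ lie in the convex hull of the Weyl orbit of $\nu$, and that $\nu$ itself occurs. Let $L^2(X)_\nu$ be the part with exponent $\nu$. If $X$ is \emph{balanced} (Definition~\ref{defn-speh}), then $L^2(Y)$ is tempered and
\begin{equation}\label{eq-intro}
L^2(Y)\cong\int^\oplus\tau\otimes\M_\tau\,d\mu(\tau)
\ \Longrightarrow\
L^2(X)_\nu\cong\int^\oplus\U(\tau)\otimes\M_\tau\,d\mu(\tau).
\end{equation}
We also give the inner product explicitly. In particular, $\U(\tau)$ is relatively discrete for $X$ if and only if $\tau$ is relatively discrete for $Y$. The unitarity of $\U(\tau)$ is part of the conclusion. We use no local Langlands correspondence, no multiplicity one theorem and no knowledge of the unitary dual, and $X$ need not be spherical.

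Every symmetric space with $H$ quasi-split is balanced. For these spaces $\nu$ is the exponent of the Arthur $\SL(2)$ in the conjectures of Sakellaridis and Venkatesh \cite[Conjectures 1.3.1 and 16.2.2]{SV}, and $Y$ is a quasi-split symmetric space with the same rank and little Weyl group as $X$. The conjectures describe $L^2(X)$ by Arthur packets. Formula \eqref{eq-intro} determines the contribution of the $L$-packets inside these Arthur packets from the tempered space $Y$. For instance, every relative discrete series of $(E_6,A_5A_1)$ on the relevant Levi subgroup yields a unitary representation of $E_8$ in the discrete spectrum of $(E_8,E_7A_1)$.

Earlier results of this kind concern individual families. Lapid and Offen \cite{LO} proved the full Plancherel formula for $\Sp_{2n}\bs\GL_{2n}$; see \cite{Muk} for two related spaces. Mao and Rallis \cite{MR} studied $\Sp_{2n}\times\Sp_{2n}\bs\Sp_{4n}$, and Gan and Gomez \cite{GG} treated spaces of small rank by the theta correspondence. The general Plancherel theorems of \cite{SV} and of Delorme \cite{Del} take the relative discrete series as their input. Over $\mathbb R$, the Langlands parameters of Flensted-Jensen's discrete series were found by Schlichtkrull \cite{Sch}. The global counterpart of the passage from $Y$ to $X$ is the residue method for periods; see \cite{PWZ}.

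The proof computes the leading asymptotics of the matrix coefficients of $L^2(X)$ in two ways, once from the fixed points of a torus on $X$ and once from the Langlands classification. Several of its ideas have known sources. The function that we maximize is the one in the temperedness criterion of Benoist and Kobayashi \cite{BK}. The choice of $\nu$ is modelled on Kempf's optimal cocharacter \cite{Kem}, and for symmetric spaces $\nu$ is the parameter that Vogan's theory attaches to the trivial $K$-type \cite{SRV}. The fixed point formula is an analogue for functions of hyperbolic localization \cite{Bra}. The uniform bound on coefficients follows an argument of Cowling, Haagerup and Howe \cite{CHH}.

We do not determine the orthogonal complement of $L^2(X)_\nu$, so we do not prove the conjectures of \cite{SV} in full. The complement vanishes for $\Sp_{2n}\bs\GL_{2n}$ by \cite{LO}. It does not vanish in general: for $\SO_4\bs\SO_5$ it contains supercuspidal representations \cite{GG}.

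The paper is arranged as follows. Section~\ref{sec-notation} fixes notation and recalls the Langlands classification. Speh representations are defined in Section~\ref{sec-speh}. In Section~\ref{sec-arthur} we compute $\nu$ and $Y$ for symmetric spaces. Section~\ref{sec-tori} contains the fixed point formula, and the main theorem is proved in Section~\ref{sec-main}.

\section{Notation and terminology}\label{sec-notation}
Let $\varpi$ be a uniformizer of $F$ and let $q$ be the order of the residue field. Algebraic groups and varieties are written in boldface, their $F$-points in regular type, and Lie algebras in gothic type.

\subsection{Reductive groups and homogeneous spaces}
Let $\mathbf G$ be connected and reductive, and let $\mathbf H$ be a reductive subgroup, possibly disconnected. Choose maximal split tori $A_H\subset A_0$ of $H$ and $G$. Let $\mf a_H\subset\mf a$ be the real spans of their cocharacters, and let $W$ be the Weyl group of $A_0$. For a Levi subgroup $M\supset A_0$, let $A_M$ be its split centre and let $\mf a_M\subset \mf a$ be the corresponding subspace.

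Take the sum of the adjoint representation and a faithful representation of $\mathbf G/[\mathbf G,\mathbf G]$. Its trace form gives a rational $W$-invariant inner product on $\mf a$, which we use to identify $\mf a$ with its dual. For a cocharacter $b$ of $A_0$, put $a_b=b(\varpi^{-1})$. For $\lambda\in\mf a_M$, let $e^\lambda$ be the positive character of $M$ with $e^\lambda(a_b)=q^{\ip\lambda b}$ for all $b$. For a parabolic subgroup $P=MN$ we write $\bar P=M\bar N$ for its opposite and put $\delta_P=|\det\Ad_{\mf n}|_F$. A minimal parabolic subgroup $P_0\supset A_0$ will be chosen in Section~\ref{sec-speh}. Define $\rho$ by $\delta_{P_0}=e^{2\rho}$. Let $K$ be a special maximal compact subgroup in good position with respect to $A_0$.

The space $X=H\bs G$ is open and closed in the set of $F$-points of the smooth affine variety $\mathbf X=\mathbf H\bs\mathbf G$. It has an invariant measure. Fix a unitary character $\xi$ of $H$. Let $C_c^\infty(X,\xi)$ be the space of smooth functions on $G$ with $f(hg)=\xi(h)f(g)$ and with compact support in $X$. Let $L^2(X,\xi)$ be its completion. The group $G$ acts by right translation.

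\subsection{Direct integrals and relative discrete series}
There is a decomposition over the unitary dual,
\begin{equation}\label{eq-direct}
L^2(X,\xi)=\int^\oplus_{\widehat G}\pi\otimes\N_\pi\,d\mu_X(\pi).
\end{equation}
The space $C_c^\infty(X,\xi)$ has countable dimension. So we can choose the components $f\mapsto f_\pi$ to be $G$-equivariant linear maps for almost all $\pi$, with image $\pi^\infty\otimes\N_\pi^0$ for a dense subspace $\N_\pi^0$ of $\N_\pi$. We call the irreducible subrepresentations of $L^2(X,\xi)$ \emph{relative discrete series}. Square integrability modulo the centre is covered by replacing $\mathbf H$ with $\mathbf A_G\mathbf H$, which is our reason for allowing the character $\xi$.

We need uniqueness of spectral decompositions without any positivity.

\begin{lem}\label{lem-unique}
Let $S$ be a smooth representation, of countable dimension, of a reductive $p$-adic group $M$. Let $m$ be a $\sigma$-finite measure on $\widehat M$. For each $\tau\in\widehat M$ let $\ell_\tau$ be a linear form on $S$ that factors through a $\tau$-isotypic quotient. If $\tau\mapsto\ell_\tau(s)$ is integrable with integral zero for every $s\in S$, then $\ell_\tau=0$ for almost all $\tau$.
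\end{lem}

\begin{proof}
We may assume that $m$ is finite. Let $s$ be fixed by a compact open subgroup. Then $\ell_\tau(s)=0$ unless $\tau$ has a nonzero vector fixed by that subgroup. The infinitesimal characters of such unitary $\tau$ lie in a compact subset of the Bernstein variety \cite{Ber}. On their closure, the Bernstein centre gives an algebra of continuous functions that separates points and is stable under complex conjugation. For $z$ in the centre we have $\ell_\tau(zs)=z(\tau)\ell_\tau(s)$. By the Stone--Weierstrass theorem, the image of the measure $\ell_\tau(s)\,dm(\tau)$ on the Bernstein variety is zero.

The map from $\widehat M$ to the Bernstein variety has finite fibres. Disintegrate $m$ along it into measures $m_c$, and let $s$ run over a basis of $S$. We get $\sum_\tau m_c(\{\tau\})\ell_\tau=0$ for almost all $c$. Nonzero forms that factor through isotypic quotients of distinct types are linearly independent, and the lemma follows.
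\end{proof}

\subsection{Exponents and Langlands quotients}\label{sec-langlands}
The facts in this subsection are standard; see \cite[XI.2]{BW} and \cite{Kon}. Let $P=MN$ contain $P_0$. Let $\tau$ be an irreducible tempered representation of $M$, with central character $\omega_\tau$. For $\lambda\in\mf a_M$ let $I(\tau,\lambda)=\iota_P^G(\tau\otimes e^\lambda)$ be the normalized induced representation. The formula
\[
\ip{\phi}{\phi'}=\int_{\bar N}\ip{\phi(\bar n)}{\phi'(\bar n)}\,d\bar n
\]
defines an invariant sesquilinear pairing of $I(\tau,\lambda)$ with $I(\tau,-\lambda)$. Suppose that $\lambda$ is positive on the roots in $N$. Then
\[
\A_\tau\phi(g)=\int_{\bar N}\phi(\bar ng)\,d\bar n
\]
converges and maps $I(\tau,\lambda)$ onto an irreducible subrepresentation $J(\tau,\lambda)$ of $\iota_{\bar P}^G(\tau\otimes e^\lambda)$. Every irreducible representation $\pi$ is obtained from exactly one triple $(P,\tau,\lambda)$. We call $\lambda(\pi)=\lambda$ the \emph{Langlands exponent} of $\pi$.

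For some $d$ and all dominant cocharacters $b$,
\begin{equation}\label{eq-bound}
|\ip{a_b\phi}{\phi'}|\ll_{\phi,\phi'}(1+|b|)^d\,q^{\ip{\lambda-\rho}{b}}.
\end{equation}
If $b\in\mf a_M$ is positive on the roots in $N$, then
\begin{equation}\label{eq-limit}
\lim_{t\to\infty}q^{t\ip{\rho-\lambda}{b}}\,\omega_\tau(a_b)^{-t}\,\ip{a_b^t\phi}{\phi'}=\ip{\A_\tau\phi(1)}{\phi'(1)}.
\end{equation}

Now suppose that $\pi=J(\tau,\lambda)$ is unitary. Let $\bar\imath$ be its inclusion in $\iota_{\bar P}^G(\tau\otimes e^\lambda)$. Its inner product defines an embedding $\imath:\pi\to I(\tau,-\lambda)$ by
\begin{equation}\label{eq-inner}
\ip{v}{v'}=\ip{\A_\tau^{-1}\bar\imath v}{\imath v'}.
\end{equation}
Here $\A_\tau^{-1}\bar\imath v$ denotes any preimage. Put $\bar pv=\bar\imath v(1)$ and $pv'=\imath v'(1)$. Both $\bar p$ and $p$ map $\pi$ onto $\tau$, and the limit \eqref{eq-limit} for the coefficient $\ip{\pi(a_b^t)v}{v'}$ equals $\ip{\bar pv}{pv'}$. The Hermitian dual of $\pi$ has Langlands data $(\bar P,\tau,-\lambda)$. Hence some element of the normalizer of $M$ fixes $\tau$ and sends $\lambda$ to $-\lambda$. It follows that
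\begin{equation}\label{eq-sign}
\omega_\tau(a_b)=\pm1\qquad\text{if $b$ is a multiple of $\lambda$.}
\end{equation}

For $\lambda\in\mf a$, let $\Xi_\lambda$ be the $K$-bi-invariant matrix coefficient of $\iota_{P_0}^Ge^\lambda$ with $\Xi_\lambda(1)=1$. It is positive, it depends only on $W\lambda$, and $\Xi_\lambda(g^{-1})=\Xi_{-\lambda}(g)$. The map $h\mapsto\int h\,\Xi_\lambda$ is a character of the spherical Hecke algebra. Let $\lambda$ be dominant. By induction in stages, $\Xi_\lambda$ is a coefficient of some $I(\tau,\lambda)$ with $M$ the centralizer of $\lambda$. So \eqref{eq-bound} and \eqref{eq-limit} apply to it. Finally,
\begin{equation}\label{eq-lower}
\Xi_\lambda(a_b)\gg q^{\ip{\lambda-\rho}{b}}\qquad\text{for dominant $b$.}
\end{equation}
To see this, restrict the positive integral over $\bar N_0$ that defines $\Xi_\lambda(a_b)$ to $a_b(\bar N_0\cap K)a_b^{-1}$.

\section{Speh representations}\label{sec-speh}
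If $V$ is an algebraic representation of a torus and $b$ is a real cocharacter, let $r_V(b)$ be the sum of the positive weights of $b$ on $V$, with multiplicities. For $b\in\mf a_H$ define
\begin{equation}\label{eq-E}
E(b)=r_{\mf h}(b)-\tfrac12r_{\mf g}(b)=\tfrac12r_{\mf g}(b)-r_{\mf g/\mf h}(b).
\end{equation}
This function is even and invariant under the Weyl group of $H$. Fix a closed Weyl chamber $\mf a_H^+$ of the identity component of $\mathbf H$.

\begin{lem}\label{lem-nu}
The function $E(b)-\frac12|b|^2$ attains its maximum on $\mf a_H^+$ at a unique point $\nu$. This point is rational, it is $H$-conjugate to $-\nu$, and
\[
E(\nu)=|\nu|^2,\qquad E(b)\le\ip\nu b\quad\text{for all }b\in\mf a_H^+.
\]
\end{lem}

\begin{proof}
On $\mf a_H^+$ the function $r_{\mf h}$ is linear and $r_{\mf g}$ is convex. So $E$ is concave and positively homogeneous there, which gives existence and uniqueness. The conjugate of $-\nu$ in $\mf a_H^+$ is also a maximum, so it equals $\nu$. The chamber is a union of rational cones on which $E$ is a rational linear form. If $\nu$ lies in the relative interior of such a cone, it is the projection of that form to the span of the cone, so it is rational. Varying $\nu$ along its ray gives $E(\nu)=|\nu|^2$. For $b\in\mf a_H^+$ and $\epsilon>0$, concavity and maximality give
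\[
\epsilon E(b)\le E(\nu+\epsilon b)-E(\nu)\le\epsilon\ip\nu b+\tfrac12\epsilon^2|b|^2.
\]
Divide by $\epsilon$ and let $\epsilon\to0$.
\end{proof}

Choose $P_0$ so that $\nu$ is dominant. Let $M$ be the centralizer of $\nu$ and let $P=MN\supset P_0$ be the corresponding parabolic subgroup. Then $P\cap H$ is parabolic in $H$, with Levi subgroup $H_M=H\cap M$.

\begin{defn}\label{defn-speh}
Put $Y=H_M\bs M$. The \emph{Speh representation} attached to an irreducible tempered representation $\tau$ of $M$ is $\U(\tau)=J(\tau,\nu)$. The space $X$ is \emph{balanced} if the character
\[
\eta=\delta_{P\cap H}\,\delta_P^{-1/2}\,e^{-\nu}
\]
of $H_M$ is trivial.
\end{defn}

For $\Sp_{2n}(F)\subset\GL_{2n}(F)$ and $b=(b_1,\dots,b_n,-b_n,\dots,-b_1)$ dominant, we have $E(b)=\sum b_i$. Thus $M=\GL_n(F)\times\GL_n(F)$, $e^\nu=|\det|^{1/2}\otimes|\det|^{-1/2}$, $Y\cong\GL_n(F)$ and $\eta=1$. The representation $\U(\delta\otimes\delta)$ is the usual Speh representation.

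For $f\in C_c^\infty(X,\xi)$ and $m\in M$, define
\begin{equation}\label{eq-radon}
Rf(m)=\int_{(N\cap H)\bs N}f(nm)\,dn,\qquad
\bar Rf(m)=\int_{(\bar N\cap H)\bs\bar N}f(\bar nm)\,d\bar n.
\end{equation}
We normalize the measures on these two spaces and on $Y$ so that their product is the measure on the tangent space $\mf g/\mf h$ of $X$. Put
\[
jf=\delta_P^{-1/2}e^{\nu}\cdot Rf,\qquad \bar\jmath f=\delta_P^{1/2}e^{-\nu}\cdot\bar Rf.
\]
The sets $HP$ and $H\bar P$ are closed in $G$. Therefore $j$ and $\bar\jmath$ map $C_c^\infty(X,\xi)$ onto $C_c^\infty(Y,\xi\eta^{-1})$ and $C_c^\infty(Y,\xi\eta)$ respectively. These two spaces are paired by integration over $Y$. For $m\in M$, $n\in N$ and $\bar n\in\bar N$,
\begin{equation}\label{eq-equiv}
j(nmf)=\delta_P^{1/2}e^{-\nu}(m)\,m\cdot jf,\qquad
\bar\jmath(\bar nmf)=\delta_P^{-1/2}e^{\nu}(m)\,m\cdot\bar\jmath f.
\end{equation}

\section{The Arthur $\SL(2)$ of a symmetric space}\label{sec-arthur}
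In this section $\theta$ is an $F$-involution of $\mathbf G$, and $\mf h$ is the sum of $\mf g^\theta$ and a central subalgebra. Over an algebraic closure of $F$, let $\mf p$ be the $(-1)$-eigenspace of $\theta$. Let $\mf l$ be the centralizer in $\mf g$ of a Cartan subspace of $\mf p$. It is a Levi subalgebra of a minimal $\theta$-split parabolic subalgebra, and $[\mf l,\mf l]\subset\mf h$. The symmetric space is called quasi-split if $\mf l$ is abelian. Write $\rho_{\mf l}$ for half the sum of the positive roots of $\mf l$.

\begin{prop}\label{prop-symmetric}
Suppose that the identity component of $\mathbf H$ is quasi-split over $F$.
\begin{enumerate}
\item The vector $\nu$ is conjugate to $\rho_{\mf l}$.
\item The symmetric space $Y$ is quasi-split. It has a Cartan subspace in common with $X$, and the same little Weyl group. The $\theta$-split part of the centre of $\mf m$ is central in $\mf g$.
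\item The space $X$ is balanced.
\end{enumerate}
\end{prop}

\begin{proof}
The centre contributes nothing to $E$, so we may assume that $\mf g$ is semisimple. Then $E=\frac12(r_{\mf h}-r_{\mf p})$. Apply Lemma~\ref{lem-nu} over the algebraic closure, using a Borel pair of $\mathbf H$ defined over $F$. By uniqueness the maximum is Galois invariant, so it lies in $\mf a_H$ and equals $\nu$. We may therefore work over the algebraic closure.

Let $\chi$ be the character $\tr(\,\cdot\mid\mf n\cap\mf h)-\frac12\tr(\,\cdot\mid\mf n)$ of $\mf m\cap\mf h$. For a cocharacter $b$ of $\mathbf H_M$ and small $\epsilon>0$,
\begin{equation}\label{eq-variation}
E(\nu+\epsilon b)=E(\nu)+\epsilon\bigl(\chi(b)+r_{\mf m\cap\mf h}(b)-\tfrac12r_{\mf m}(b)\bigr).
\end{equation}
We use the following descent. Let $\mf c\subset\mf m\cap\mf p$ be the Lie algebra of a torus, and denote centralizers of $\mf c$ by primes. A generic element of $\mf c$ gives an isomorphism of $\mf h'$-modules $\mf h/\mf h'\to\mf p/\mf p'$. So the restrictions of $E$ and $\chi$ to $\mf h'$ and $\mf m'\cap\mf h$ are the corresponding functions for the pair $(\mf g',\mf h')$.

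(1) Take $\mf c$ to be a Cartan subspace of $\mf m\cap\mf p$. Then $\mf m'=\mf c\oplus(\mf m'\cap\mf h)$. By \eqref{eq-variation} for $(\mf g',\mf h')$ and the maximality of $\nu$,
\[
\chi(b)+\tfrac12r_{\mf m'}(b)\le\ip\nu b
\]
for all cocharacters $b$ of $\mf m'\cap\mf h$. Applying this to $b$ and $-b$ gives $r_{\mf m'}=0$, and $\chi=\nu$ on $\mf m'\cap\mf h$. Thus $\mf m'$ is a Cartan subalgebra of $\mf g'$, and $\nu$ is regular in $\mf g'$.

The roots of $\mf g'$ vanish on $\mf c$, so each root space lies in $\mf h$ or in $\mf p$. Order the roots by $\nu$. Let $\rho'$ be half the sum of the positive roots, and let $s$ be the sum of those positive roots whose root spaces lie in $\mf p$. The identity $\chi=\nu$ reads $\nu=\rho'-s$. For a simple root $\beta$ we get $1-s(\beta^\vee)>0$, hence $s(\beta^\vee)\le0$. A sum of positive roots that is antidominant is empty. So $\mf p'=\mf c$. This says that $\mf c$ is a Cartan subspace of $\mf p$, that $\mf g'=\mf l$, and that $\nu=\rho_{\mf l}$.

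(2) We have just seen that $\mf c$ is a common Cartan subspace and that its centralizer in $\mf m$ is abelian. An element of $\mathbf H$ normalizing $\mf c$ normalizes $\mf l$. After multiplication by an element of the group with Lie algebra $[\mf l,\mf l]$, it fixes $\rho_{\mf l}$ and so lies in $\mathbf M$. Hence the little Weyl groups agree. The $\theta$-split part of the centre of $\mf m$ lies in $\mf c$ and is fixed by this group, so it is central in $\mf g$.

(3) We must show that $\chi=\nu$ on all of $\mf m\cap\mf h$. By the restricted root decomposition, $\mf m\cap\mf h$ is spanned by its intersections with the centralizers of $\mf c$ and of the root hyperplanes in $\mf c$. Descent reduces us to a $\theta$-simple pair of rank at most one, with $\nu=\rho_{\mf l}$. If the rank is zero, the claim is clear. The pairs of rank one are listed below in the standard coordinates of $\mf h$; the first family includes $(\mf{sl}_2\times\mf{sl}_2,\mf{sl}_2)$. We write $\rho(V)$ for half the sum of the weights of $V$, so that $\chi=\rho(\mf n\cap\mf h)-\rho(\mf n\cap\mf p)$.
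\[
\begin{array}{l|l|l|l}
(\mf g,\mf h)&\nu&\rho(\mf n\cap\mf h)&\rho(\mf n\cap\mf p)\\ \hline
(\mf{so}_{k+1},\mf{so}_k)&(\frac{k-3}2,\frac{k-5}2,\dots,0)&\nu+\frac12\sgn\nu&\frac12\sgn\nu\\[2pt]
(\mf{sl}_{k+1},\mf{gl}_k)&(\frac{k-2}2,\dots,0,\dots,\frac{2-k}2)&\nu+\frac12\sgn\nu&\frac12\sgn\nu\\[2pt]
(\mf{sp}_{2k+2},\mf{sp}_2\times\mf{sp}_{2k})&(\frac12;k-1,\dots,1,\frac12)&(1;k,\dots,1)&(\frac12;1,\dots,1,\frac12)\\[2pt]
(\mf f_4,\mf{so}_9)&\frac14(9,7,3,1)&\frac14(14,10,6,2)&\frac14(5,3,3,1)
\end{array}
\]
In the first two rows $\nu$ is the half-sum of positive roots of $\mf{so}_{k-1}$ or $\mf{gl}_{k-1}$, padded with a zero where needed, and $\sgn$ is taken coordinatewise. In the last row $[\mf l,\mf l]=\mf{spin}_7$ and $\mf p$ is the spin representation. In each row $\chi=\nu$. A power of $\eta$ is the absolute value of an algebraic character whose differential is a multiple of $\chi-\nu$. Hence $\eta=1$.
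\end{proof}

The next table describes $Y$, up to central factors and isogeny, for the irreducible symmetric spaces that are not quasi-split. The Levi subgroup $M$ is read off from the weighted Dynkin diagram of the principal nilpotent element of the dual of $\mf l$. The table is not used in any proof.
\[
\begin{array}{l|l}
X&Y\\ \hline
\Sp_{2n}\bs\GL_{2n}&\text{the group }\GL_n\\
\GL_r\times\GL_s\bs\GL_{r+s},\ s>r&\GL_r\times\GL_{r+e}\bs\GL_{2r+e},\ e\in\{0,1\}\\
\SO_r\times\SO_s\bs\SO_{r+s},\ s>r&\SO_r\times\SO_{r+e}\bs\SO_{2r+e},\ e\in\{1,2\}\\
\Sp_{2r}\times\Sp_{2s}\bs\Sp_{2r+2s},\ s\ge r&\GL_r\times\GL_r\bs\GL_{2r}\\
\GL_n\bs\SO_{2n}&\GL_r\times\GL_r\bs\GL_{2r},\ r=\lfloor n/2\rfloor\\
B_4\bs F_4&\GL_1\times\GL_1\bs\GL_2\\
F_4\bs E_6&\text{the group }\SL_3\\
D_5T_1\bs E_6&\GL_2\times\GL_2\bs\GL_4\\
E_6T_1\bs E_7&\GL_3\times\GL_3\bs\GL_6\\
D_6A_1\bs E_7\ \text{ and }\ E_7A_1\bs E_8&A_5A_1\bs E_6
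\end{array}
\]
Here $e\equiv s-r$ modulo $2$.

\begin{rmk}
Let $G$ be split. In \cite{SV}, an Arthur parameter $\psi$ is $X$-distinguished if it factors through a morphism $G_X^\vee\times\SL(2,\mathbb C)\to G^\vee$ whose second factor is principal in the dual of $\mf l$. The Langlands parameter $w\mapsto\psi(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2}))$ then has exponent $\rho_{\mf l}$. By Proposition~\ref{prop-symmetric}, the members of its $L$-packet should be Speh representations in our sense.
\end{rmk}

\section{Tori and parabolic subgroups: fixed points in $H\bs G$}\label{sec-tori}
We return to a general reductive subgroup $H$. Choose an equivariant closed embedding of $\mathbf X$ in a linear representation $\mathbf V$ of $\mathbf G$. Call cocharacters $b_1,\dots,b_k$ of $A_0$ \emph{compatible} if each weight of $A_0$ on $V$ or on $\mf g$ is either nonnegative on all of them or nonpositive on all of them.

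Fix such a family, let $A'$ be the torus that it generates, and put $b_\Sigma=\sum b_i$. Let $P'=M'N'$ be the parabolic subgroup whose roots are nonnegative on $b_\Sigma$. Write $V=V^+\oplus V^0\oplus V^-$, where $a_{b_\Sigma}$ contracts $V^+$, fixes $V^0$ and expands $V^-$. Put
\[
X^0=X\cap V^0,\qquad X^\pm=X\cap(V^\pm\oplus V^0).
\]
Thus $X^0$ is the set of fixed points of $A'$. The projection $X\to V^0$ is $A'$-invariant, and on $X^\pm$ it is the map $x\mapsto\lim_{t\to\pm\infty}xa_{b_\Sigma}^t$.

If $z=Hg\in X^0$, then its stabilizer $H_z=g^{-1}Hg$ contains $A'$. Let $\xi_z$ be the conjugate of $\xi$. Define $R_zf$ and $\bar R_zf$ by \eqref{eq-radon}, with $(H,P)$ replaced by $(H_z,P')$ and $f$ replaced by $f(g\,\cdot)$. We use the same normalization of measures.

\begin{prop}\label{prop-fixed}
Let $f,f'\in C_c^\infty(X,\xi)$. There is a $T$ such that, for $b=\sum t_ib_i$ with all $t_i\ge T$,
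\[
\ip{a_bf}{f'}=\sum_{z\in X^0/M'}\xi_z(a_b)\,q^{-r_{\mf g/\mf h_z}(b)}\int_{(H_z\cap M')\bs M'}\bar R_zf(m)\,\overline{R_zf'(m)}\,dm.
\]
Only finitely many terms are nonzero.
\end{prop}

\begin{proof}
\emph{Step 1: a chart at a fixed point.} Let $z\in X^0$, and take it as the base point. Choose an $A'$-stable complement $\mf q=\mf q_+\oplus\mf q_0\oplus\mf q_-$ of $\mf h_z$, with $\mf q_+\subset\mf n'$, $\mf q_0\subset\mf m'$ and $\mf q_-\subset\bar{\mf n}'$. By complete reducibility there is a regular map $\varphi:\mathbf X\to\mf q$ with $\varphi(z)=0$, with differential the identity at $z$, and with $\varphi(xa)=\Ad(a^{-1})\varphi(x)$ for $a\in A'$. For small $v\in\mf q$ put
\[
\gamma(v)=\exp(v_+)\exp(v_-)\exp(v_0).
\]
Let $L=L_+\oplus L_0\oplus L_-$ be a lattice that is a sum of lattices in the weight spaces of $\mf q$. Multiply it by a large power of $\varpi$. Then $v\mapsto z\gamma(v)$ is a measure-preserving bijection from $L$ to a compact open set $U\subset X$, and $v\mapsto\varphi(z\gamma(v))$ is a measure-preserving bijection of $L$.

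The latter map sends each of $L_0$ and $L_\pm\oplus L_0$ into itself, hence onto itself by the inverse function theorem. Since $\varphi(X^0)\subset\mf q_0$ and $\varphi(X^\pm)\subset\mf q_\pm\oplus\mf q_0$, we obtain
\begin{equation}\label{eq-chart}
U\cap X^0=z\gamma(L_0),\qquad U\cap X^\pm=z\gamma(L_\pm\oplus L_0).
\end{equation}
So the $M'$-orbits $Z$ in $X^0$ are open and closed. If $x\in X^+$ has limit $z$, then $xa_{b_\Sigma}^t\in U\cap X^+\subset zP'$ for large $t$. Hence $X^+$ is the disjoint union of the open and closed subsets $ZN'$. Likewise $X^-$ is the disjoint union of the sets $Z\bar N'$. In particular the sum in the proposition is finite.

\emph{Step 2: the shape of the formula.} Let $B(f,f')$ be the germ of the function $b\mapsto\ip{a_bf}{f'}$ as all $t_i\to\infty$. Suppose that $x\in\operatorname{supp}f'$ and $xa_b\in\operatorname{supp}f$. Then the $V^-$-component of $x$ tends to $0$ uniformly as all $t_i\to\infty$. By compactness, $B(f,f')=0$ if $f'$ vanishes on $X^+$. For $n\in N'$ we have $a_b^{-1}na_b\to1$, so $B(f,nf')=B(f,f')$. Thus $B$ depends on $f'$ only through the $N'$-coinvariants of its restriction to $X^+$, that is, through the functions $R_zf'$. In the same way it depends on $f$ only through the functions $\bar R_zf$.

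Let $\beta$ be a locally constant function on $V^0$, pulled back to $X$. It is $A'$-invariant, so $B(\beta f,f')=B(f,\bar\beta f')$. Multiplication by $\beta$ commutes with $R_z$ and $\bar R_z$. Therefore $B(f,f')$ is a linear function of the products $\bar R_zf\cdot\overline{R_zf'}$, which together form an element of $C_c^\infty(X^0)$. This linear function is $M'$-invariant, because $M'$ commutes with $a_b$. By uniqueness of the invariant measure on each orbit,
\[
B(f,f')=\sum_{z}c_z\int\bar R_zf\cdot\overline{R_zf'}
\]
for certain germs $c_z$ that do not depend on $f$ and $f'$.

\emph{Step 3: the coefficients.} Let $f$ be supported on $U$, with $f(\gamma(v))=1$ for $v\in L$. Put $D=\{v\in L:\Ad(a_b^{-1})v\in L\}$. The weights of $A'$ on $\mf q$ are symmetric about $0$, so $\vol D=q^{-r_{\mf q}(b)}\vol L$. For $v\in D$ we have
\[
\gamma(v)a_b=a_b\,\gamma(\Ad(a_b^{-1})v).
\]
So the set $\{x\in U:xa_b\in U\}$ contains $z\gamma(D)$. It is contained in $U\cap\varphi^{-1}(D)$, which has the same volume. These compact open sets are therefore equal, and
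\[
\ip{a_bf}{f}=\xi_z(a_b)\,q^{-r_{\mf q}(b)}\vol L.
\]
By \eqref{eq-chart}, the functions $R_zf$ and $\bar R_zf$ are supported on the image of $\exp L_0$. On $\exp L_0$ they equal $\vol L_+$ and $\vol L_-$. Their pairing is $\vol L$, and the other orbits contribute nothing. This gives the value of $c_z$.
\end{proof}

Let $b_\nu$ be a positive multiple of $\nu$ that is twice a cocharacter of $A_H$, and put
\[
a=a_{b_\nu},\qquad \kappa=q^{\ip{\rho-\nu}{b_\nu}}.
\]
Since $\nu$ is $H$-conjugate to $-\nu$, we have $\xi(a)=1$.

\begin{cor}\label{cor-asymp}
Let $f,f'\in C_c^\infty(X,\xi)$.
\begin{enumerate}
\item We have $|\ip{gf}{f'}|\ll_{f,f'}\Xi_\nu(g)$ for $g\in G$.
\item We have $\lim_{t\to\infty}\kappa^t\ip{a^tf}{f'}=\ip{\bar\jmath f}{jf'}$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $b$ be a dominant cocharacter that fixes $z=Hg$. Then $gbg^{-1}$ is $H$-conjugate to some $b'\in\mf a_H^+$, and $b'\in Wb$. By \eqref{eq-E} and Lemma~\ref{lem-nu},
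\begin{equation}\label{eq-ineq}
r_{\mf g/\mf h_z}(b)=\ip\rho b-E(b')\ge\ip\rho b-\ip\nu{b'}\ge\ip{\rho-\nu}{b}.
\end{equation}

(1) We claim that $|\ip{a_bf}{f'}|\ll q^{\ip{\nu-\rho}b}$ on the monoid generated by any compatible dominant family $b_1,\dots,b_k$. If all $t_i\ge T$, this follows from Proposition~\ref{prop-fixed} and \eqref{eq-ineq}. If some $t_i<T$, replace $f$ by one of the finitely many functions $a_{b_i}^{t_i}f$ and use induction on $k$. Finitely many translates of such monoids cover the dominant cocharacters. Now apply \eqref{eq-lower}, the Cartan decomposition, and the $K$-finiteness of $f$ and $f'$.

(2) Apply Proposition~\ref{prop-fixed} to the single cocharacter $b_\nu$. For $b=b_\nu$, equality in \eqref{eq-ineq} holds if and only if $b'=b_\nu$, by the Cauchy--Schwarz inequality. This means that $g\in HM$. So the orbit $Y$ contributes $\kappa^{-t}\ip{\bar\jmath f}{jf'}$, and every other orbit contributes $o(\kappa^{-t})$.
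\end{proof}

\section{Application of the Langlands classification}\label{sec-main}
Let $L^2(X,\xi)_\nu$ be the part of \eqref{eq-direct} on which $\lambda(\pi)=\nu$. Write $f_\nu$ for the projection of $f$ to it. When $X$ is balanced, fix a decomposition
\[
L^2(Y,\xi)=\int^\oplus_{\widehat M}\tau\otimes\M_\tau\,d\mu(\tau),\qquad\M_\tau\neq0,
\]
and put
\[
\bar F_\tau f(g)=(\bar\jmath(gf))_\tau,\qquad F_\tau f(g)=(j(gf))_\tau.
\]
By \eqref{eq-equiv}, these functions lie in $\iota_{\bar P}^G(\tau\otimes e^\nu)\otimes\M_\tau$ and $\iota_P^G(\tau\otimes e^{-\nu})\otimes\M_\tau$ respectively. We can now state our main result.

\begin{thm}\label{thm-main}
Let $H$ be a reductive subgroup of $G$ and let $\xi$ be a unitary character of $H$.
\begin{enumerate}
\item If $\pi$ is irreducible and weakly contained in $L^2(X,\xi)$, then $\lambda(\pi)$ lies in the convex hull of $W\nu$. Moreover $L^2(X,\xi)_\nu\ne0$.
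\item Suppose that $X$ is balanced; for example, let $X$ be a symmetric space with $H$ quasi-split. For $\mu$-almost all $\tau$, the representation $\tau$ is tempered and $\U(\tau)$ is unitary. We have
\[
L^2(X,\xi)_\nu\cong\int^\oplus\U(\tau)\otimes\M_\tau\,d\mu(\tau).
\]
\item Under the same hypothesis, let $f,f'\in C_c^\infty(X,\xi)$. For almost all $\tau$, the vector $\bar F_\tau f$ lies in the image of $\A_\tau$ and $F_\tau f'$ annihilates the kernel of $\A_\tau$. We have
\[
\ip{f_\nu}{f'_\nu}=\int\ip{\A_\tau^{-1}\bar F_\tau f}{F_\tau f'}\,d\mu(\tau).
\]
\end{enumerate}
\end{thm}

\begin{proof}
We use Propositions~\ref{prop-uniform} and~\ref{prop-leading} below. The first gives the bound in (1). The second states that
\begin{equation}\label{eq-key}
\ip{\bar\jmath f}{jf'}=\int_{\lambda(\pi)=\nu}\ip{\bar pf_\pi}{pf'_\pi}\,d\mu_X(\pi).
\end{equation}
The left side is not identically zero, because $j$ and $\bar\jmath$ are surjective. This proves (1).

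Suppose that $X$ is balanced. The left side of \eqref{eq-key} is then an inner product in $L^2(Y,\xi)$. Let $\mu'$ be the measure on $\widehat M$ obtained from the restriction of $\mu_X$ to $\{\lambda(\pi)=\nu\}$ by the injection $\U(\tau)\mapsto\tau$. It is carried by tempered $\tau$ for which $\U(\tau)$ is unitary. Let $u$ and $u'$ be the densities of $\mu$ and $\mu'$ with respect to $\mu+\mu'$. For fixed $f'$ put
\[
\ell_\tau(f)=u(\tau)\ip{(\bar\jmath f)_\tau}{(jf')_\tau}-u'(\tau)\ip{\bar pf_{\U(\tau)}}{pf'_{\U(\tau)}}.
\]
Let $M$ act on $C_c^\infty(X,\xi)$ by right translation twisted by $\delta_P^{1/2}e^{-\nu}$. By \eqref{eq-equiv} and the definition of $\bar p$, the form $\ell_\tau$ factors through a $\tau$-isotypic quotient. By \eqref{eq-key} its integral is zero. Apply Lemma~\ref{lem-unique} with $f'$ running over a basis. We find that, for almost all $\tau$, the two sesquilinear forms in the definition of $\ell_\tau$ are equal.

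The first form is nonzero almost everywhere on $\{u\ne0\}$, since $j$ and $\bar\jmath$ are surjective. The second is nonzero almost everywhere on $\{u'\neq0\}$, since $p$ and $\bar p$ are surjective. So $\mu$ and $\mu'$ are equivalent. After rescaling the inner products on the $\N_\pi$, we may assume that $\mu=\mu'$. For almost all $\tau$, with $\pi=\U(\tau)$, we then have
\begin{equation}\label{eq-pointwise}
\ip{(\bar\jmath f)_\tau}{(jf')_\tau}=\ip{\bar pf_\pi}{pf'_\pi}\qquad\text{for all }f,f'.
\end{equation}

The maps $f\mapsto(\bar\jmath f)_\tau$ and $f\mapsto(jf)_\tau$ both have image $\tau^\infty\otimes\M_\tau^0$, with $\M_\tau^0$ dense in $\M_\tau$. The maps $f\mapsto\bar pf_\pi$ and $f\mapsto pf_\pi$ both have image $\tau^\infty\otimes\N_\pi^0$. The inner products on these images are nondegenerate. Hence $f\mapsto(\bar\jmath f)_\tau$ and $f\mapsto\bar pf_\pi$ have the same kernel, namely the left kernel of \eqref{eq-pointwise}. The same holds on the right. By Schur's lemma there are linear isomorphisms $\alpha,\alpha':\N_\pi^0\to\M_\tau^0$ with
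\[
(\bar\jmath f)_\tau=(\bar p\otimes\alpha)f_\pi,\qquad(jf')_\tau=(p\otimes\alpha')f'_\pi,\qquad\ip{\alpha x}{\alpha'y}=\ip xy.
\]
In particular the separable Hilbert spaces $\N_\pi$ and $\M_\tau$ have the same dimension. This proves (2).

Replacing $f$ and $f'$ by their translates gives $\bar F_\tau f=(\bar\imath\otimes\alpha)f_\pi$ and $F_\tau f'=(\imath\otimes\alpha')f'_\pi$. This proves the first two assertions of (3). By \eqref{eq-inner}, the integrand in (3) equals $\ip{f_\pi}{f'_\pi}$.
\end{proof}

\begin{cor}\label{cor-discrete}
\begin{enumerate}
\item Let $X$ be balanced. Then $\tau\mapsto\U(\tau)$ is a bijection from the relative discrete series of $(Y,\xi)$ onto the relative discrete series of $(X,\xi)$ with Langlands exponent $\nu$. It preserves multiplicities.
\item Let $\mathbf H=\mathbf G^\theta$ have quasi-split identity component, and suppose that the residual characteristic is odd. If $\tau$ is an $M^\theta$-distinguished discrete series representation of $M$, then $\U(\tau)$ is unitary and occurs in the discrete spectrum of $H\bs G$ modulo the centre.
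\end{enumerate}
\end{cor}

\begin{proof}
Part (1) compares the atoms in Theorem~\ref{thm-main}(2). For (2) we use the result of Kato and Takano \cite[Proposition 4.10]{KT} that a distinguished discrete series representation is relatively square integrable. Thus $\tau$ embeds in the functions on $M$ that are square integrable modulo $A_MM^\theta$. By Proposition~\ref{prop-symmetric}(2), the group $A_GM^\theta$ has finite index in $A_MM^\theta$. Let $H'=(\mathbf A_G\mathbf H)(F)$. The group $H'/H$ is abelian, and $A_GH$ has finite index in $H'$. So $\tau$ embeds in $L^2((H'\cap M)\bs M,\xi)$ for some unitary character $\xi$ of $H'/H$. The pair $(G,H')$ has the same $\nu$ and is balanced. Now apply (1).
\end{proof}

For $\Sp_{2n}\bs\GL_{2n}$ and $\tau=\delta\otimes\delta$, part (2) is the theorem of \cite{Smith}. It remains to prove the two propositions. Neither assumes that $X$ is balanced.

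\subsection{A uniform bound}
\begin{prop}\label{prop-uniform}
Let $\pi$ be irreducible and weakly contained in $L^2(X,\xi)$. Let $K_0$ be an open subgroup of $K$. For $v,v'\in\pi^{K_0}$ and $g\in G$,
\[
|\ip{\pi(g)v}{v'}|\le[K:K_0]^2\,\Xi_\nu(g)\,\|v\|\,\|v'\|.
\]
Moreover $\lambda(\pi)$ lies in the convex hull of $W\nu$.
\end{prop}

\begin{proof}
Let $\Pi=L^2(X,\xi)$ and $C=[K:K_0]^2$. Let $h_0$ and $h$ be the bi-invariant probability measures on $K_0gK_0$ and $KgK$, so that $h_0\le Ch$. The operator $S=\Pi(h_0^**h_0)$ is bounded and positive. By the spectral theorem and the density of $C_c^\infty(X,\xi)$,
\[
\|S\|=\sup_{f\in C_c^\infty(X,\xi)}\ \lim_{k\to\infty}\ip{S^kf}{f}^{1/k}.
\]
By Corollary~\ref{cor-asymp}(1),
\[
\ip{S^kf}f\ll_fC^{2k}\int(h^**h)^{*k}\,\Xi_\nu=\bigl(C^2\,\Xi_\nu(g^{-1})\,\Xi_\nu(g)\bigr)^k.
\]
Since $-\nu\in W\nu$, we have $\Xi_\nu(g^{-1})=\Xi_\nu(g)$. Therefore $\|\pi(h_0)\|\le\|\Pi(h_0)\|\le C\,\Xi_\nu(g)$, which is the first claim.

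Let $\pi$ have Langlands data $(P_1,\tau,\lambda)$, with Levi subgroup $M_1$. Let $b\in\mf a_{M_1}$ be a cocharacter that is positive on the roots in the unipotent radical of $P_1$. Compare \eqref{eq-limit} for $\pi$ with \eqref{eq-bound} for $\Xi_\nu$. This gives $\ip\lambda b\le\ip\nu b$. By continuity the inequality holds for all dominant $b\in\mf a_{M_1}$.

Now let $b\in\mf a$ be dominant. Its projection $b_1$ to $\mf a_{M_1}$ is dominant, and $b-b_1$ is a nonnegative combination of simple roots. Hence
\[
\ip\lambda b=\ip\lambda{b_1}\le\ip\nu{b_1}\le\ip\nu b.
\]
For dominant $\lambda$, these inequalities say that $\lambda$ is in the convex hull of $W\nu$.
\end{proof}

\subsection{The leading term}
\begin{prop}\label{prop-leading}
The identity \eqref{eq-key} holds for all $f,f'\in C_c^\infty(X,\xi)$, and its right side converges absolutely.
\end{prop}

\begin{proof}
We have
\[
\kappa^t\ip{a^tf}{f'}=\int\kappa^t\ip{\pi(a^t)f_\pi}{f'_\pi}\,d\mu_X(\pi).
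\]
By Corollary~\ref{cor-asymp}(2), the left side tends to $\ip{\bar\jmath f}{jf'}$. By \eqref{eq-limit}, the sequence $\kappa^t\,\Xi_\nu(a^t)$ is bounded. So by Proposition~\ref{prop-uniform}, the integrand is bounded by a constant times the integrable function $\|f_\pi\|\,\|f'_\pi\|$, uniformly in $t$.

If $\lambda(\pi)\neq\nu$, then $\ip{\lambda(\pi)}\nu<|\nu|^2$, because $\lambda(\pi)$ lies in the convex hull of $W\nu$. By \eqref{eq-bound} the integrand tends to $0$. If $\pi=\U(\tau)$, then $\omega_\tau(a)=1$, by \eqref{eq-sign} and the choice of $b_\nu$. By \eqref{eq-limit} the integrand tends to $\ip{\bar pf_\pi}{pf'_\pi}$. The proposition follows by dominated convergence.

The same dichotomy settles the measurability used in this section. By Casselman's theorem on characters and Jacquet modules \cite{Cas}, the normalized traces of $\pi$ at $ma^t$, for $m\in M$, tend to $0$ in the first case and to the traces of $\tau$ at $m$ in the second. So the set $\{\lambda(\pi)=\nu\}$ and the map $\U(\tau)\mapsto\tau$ are Borel on the support of $\mu_X$.
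\end{proof}

\begin{rmk}
Unbalanced spaces exist when $H$ is not quasi-split. An example is given by the unitary groups of quaternionic Hermitian spaces of dimensions $2$ and $3$ inside the unitary group of their orthogonal sum. For such spaces \eqref{eq-key} and Lemma~\ref{lem-unique} still determine $L^2(X,\xi)_\nu$. The inner product of $L^2(Y,\xi)$ is then replaced by the pairing of $C_c^\infty(Y,\xi\eta)$ with $C_c^\infty(Y,\xi\eta^{-1})$.
\end{rmk}

\end{document}
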